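\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\newcommand{\E}{{\sf E}}
\newcommand{\one}{{\bf 1}}
\newcommand{\f}{{\cal F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\mn}{\medskip\noindent}

\begin{document}

\title{Sharp exponents for influential coalitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for a Boolean function of $n$ variables with expectation
$\exp[-n^{1-c}]$, some coalition of size $(1/2-\delta)n$ can force the value 1
with probability at least $\exp[-n^{1-\kappa c+o(1)}]$, where
$\kappa=1/\log_2(1+2\delta)$, and that this is best possible. This answers a
question of Kahn and Kalai and gives the correct form of a conjecture of Chor.
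We also find the threshold for coalitions of size $n/2$, which was asked for by
Bourgain, Kahn and Kalai.
\end{abstract}

\section{Introduction}\label{Intro}

Throughout, $f:\{0,1\}^n\to\{0,1\}$ is a Boolean function, not identically zero,
and $\mu(f)$ is its expectation under the uniform measure $\mu$. We write $\log$
for $\log_2$. For $S\sub[n]=\{1,\ldots,n\}$ let
\[
J^+_S(f)=\mu\bigl(\{x:\ f(y)=1\mbox{ for some $y$ agreeing with $x$ outside $S$}\}\bigr).
\]
This is the probability that the coalition $S$, having seen the other variables,
can make $f$ equal to 1. The difference $I_S^+(f)=J^+_S(f)-\mu(f)$ is the
{\em influence of $S$ toward one} of Ben-Or and Linial \cite{BL}.

Fix $\delta\in(0,1/2)$ and consider coalitions of size $(1/2-\delta)n$. The theorem
of Kahn, Kalai and Linial \cite{KKL} (``KKL'') has two consequences, each for some
small $c=c_\delta>0$. If $\mu(f)=1/2$, then some coalition has
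$J_S^+(f)\ge 1-n^{-c}$. If $\mu(f)\ge n^{-c}$, then some coalition has
$J_S^+(f)\ge 0.9$. Chor conjectured that the first $n^{-c}$ could be made
exponentially small, and Kalai conjectured the same for the second.

Kahn and Kalai \cite{KK} disproved both conjectures. They constructed functions
with $\mu(f)=1/2$ and $J_S^+(f)<1-n^{-C}$ for all coalitions $S$, and functions with
$\mu(f)>\exp[-n^{1-c}]$ and $J_S^+(f)\le\exp[-n^{\alpha}]$ for all $S$, where
$C,c,\alpha>0$ depend on $\delta$. They asked how large $\mu(f)$ can be if no
coalition is influential, and left open whether it can be as large as $n^{-\beta}$
for a constant $\beta$. The best positive result we know is due to Bourgain, Kahn
and Kalai \cite{BKK} (see also \cite{BKK1}): for each $C$ there is a $\delta>0$ for
which $\mu(f)>n^{-C}$ guarantees a coalition with $J_S^+(f)>0.9$.

Our main result determines all of these exponents, for every $\delta$.

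\begin{thm}\label{main}
Fix $\delta\in(0,1/2)$ and let $\kappa=1/\log(1+2\delta)$.

\mn
{\rm (a)} For each $b\in(1,\kappa)$ there is a $C$ such that, for large $n$ and any
$f$, with $\mu(f)=e^{-L}$ say, some $S$ of size at most $(1/2-\delta)n$ satisfies
\[
J_S^+(f)\ge \exp\bigl[-Cn(L/n)^b\bigr].
\]
{\rm (b)} For each $c>0$ there is a $C$ such that, for large $n$ and any
$L\in[n^{-c},n]$, there is a monotone $f$ with $\mu(f)\ge e^{-L}$ and
\[
J_S^+(f)\le \exp\left[-\frac{n(L/n)^{\kappa}}{C\log^2n}\right]
\]
for every $S$ of size at most $(1/2-\delta)n$.
\end{thm}

Taking $L$ constant, and then $L=n^{1-1/\kappa\pm\eps}$, gives the two cases
discussed above.

\begin{cor}\label{cor}
Fix $\alpha\in(0,1)$ and let $J(f)=\max\{J_S^+(f):|S|\le(1/2-\delta)n\}$, with
$\delta$ and $\kappa$ as above. Then
\begin{align}
\min\{J(f):\mu(f)\ge\alpha\}&=1-n^{1-\kappa+o(1)},\label{chor}\\
\max\{\mu(f):J(f)<\alpha\}&=\exp\bigl[-n^{1-1/\kappa+o(1)}\bigr].\label{thresh}
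\end{align}
\end{cor}

Thus \eqref{chor} is the correct form of Chor's conjecture, and \eqref{thresh}
answers the question of \cite{KK}. (That question is phrased with $I_S^+$ and
$\mu(f)<1/2$, which makes no difference when $\alpha<1/2$.) For example, coalitions
of size $0.1n$ become influential at $\mu(f)=\exp[-n^{0.152\ldots}]$, the exponent
being $\log(10/9)$. In particular, every function of polynomially small expectation
has a coalition of size $\eps n$ with influence $1-o(1)$, for each fixed $\eps>0$.

As $\delta\to0$ the exponent in \eqref{thresh} tends to 1. Bourgain, Kahn and Kalai
\cite{BKK} asked what happens at $\delta=0$: what expectation guarantees an $S$ of
size $n/2$ with $J_S^+(f)\ge1/2$? The answer is $\exp[-n/(\log n)^{2+o(1)}]$.

\begin{thm}\label{half}
{\rm (a)} For each $\eps>0$ and large $n$, if
$\mu(f)\ge\exp[-n/(\log n)^{2+\eps}]$ then $J_S^+(f)\ge1-1/n$ for some $S$ of size
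at most $n/2$.

\mn
{\rm (b)} For large $n$ there is a monotone $f$ with
\[
\mu(f)\ge\exp\bigl[-O\bigl(n(\log\log n/\log n)^2\bigr)\bigr]
\]
and $J_S^+(f)\le\exp[-n^{1/3}]$ for every $S$ of size at most $n/2$.
\end{thm}

Most of the work is in the two positive statements. They come from a result on
biased measures that does not involve the dimension (Theorem~\ref{core} below),
and are proved in Section~\ref{s:pos}. The examples, in Section~\ref{s:ex}, are
random conjunctions of clauses, as in \cite{KK}, whose construction was in turn
inspired by Ajtai and Linial \cite{AL}. Ours use literals of one sign only, which
makes them monotone and allows a short analysis.

\section{Background and perspective}\label{s:bac}

\subsubsection*{Trace}

We identify subsets of a finite set $V$ with vectors in $\{0,1\}^V$, and write
$x+i$ for $x\cup\{i\}$. The {\em trace} of $\f\sub2^V$ on $T\sub V$ is
$\f_{|T}=\{x\cap T:x\in\f\}$. We call $\f$ a {\em down-set} if it is closed under
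taking subsets, in which case $\f_{|T}=\f\cap2^T$. Let $\mu_s$ be the product
measure in which each coordinate is 1 with probability $s$, and set
\[
h_s(\f)=\ln(1/\mu_s(\f)).
\]
A trace on $T$ is always measured in $2^T$. So if $\f=f^{-1}(1)$ and $T=[n]\sm S$,
then
\begin{equation}\label{Jh}
\ln(1/J_S^+(f))=h_{1/2}(\f_{|T}).
\end{equation}
Alon \cite{Alon} and Frankl \cite{Frankl} showed that for any $\f\sub2^{[n]}$ there
is a down-set $\f'$ with $|\f'|=|\f|$ and $|\f'_{|T}|\le|\f_{|T}|$ for all $T$.
It is therefore enough to prove our positive results for down-sets. The
corresponding problem for families of polynomial size was studied by Alon,
Moshkovitz and Solomon \cite{AMS}.

\subsubsection*{Changing the bias}

Suppose $\f$ consists of the sets containing none of $2m$ given disjoint $k$-sets
(so $\f$ is a ``dual tribes'' function, with 0 and 1 exchanged). For fixed
$0<r<s<1$ and large $k$ we have $h_s(\f)\approx2ms^k$. Deleting $m$ coordinates
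leaves at least $m$ of the $k$-sets intact, so the resulting trace has
$h_r\ge mr^k=m(s^k)^{\ln r/\ln s}$. The next statement says that, as far as the
exponent is concerned, no down-set does worse.

\begin{thm}\label{core}
Let $0<r<s<1$ and $1<b<\ln r/\ln s$. There is a $C=C(r,s,b)$ such that for any
finite $V$, nonempty down-set $\f\sub2^V$ and $m>0$, some $S\sub V$ with $|S|\le m$
satisfies
\[
h_r(\f_{|V\sm S})\le Cm\,\bigl(h_s(\f)/m\bigr)^b .
\]
\end{thm}

Theorem~\ref{main}(a) follows by first passing to a random set of about
$(1/2+\delta)n$ coordinates, on which the relevant bias is $s=1/(1+2\delta)$, and
then taking $r=1/2$. This is the source of $\kappa$.

\subsubsection*{Influence}

The outline of our argument is that of KKL and of Friedgut's junta theorem
\cite{Fr98}. One deletes the coordinates that often matter, and applies
hypercontractivity to the rare events on which the others matter. The difficulty
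here is that $\f$ may have very small measure. The events must then be measured
relative to $\f$, and the conditional measure on $\f$ need not be hypercontractive
in any useful sense.

We get around this by using a different measure on $\f$, obtained by maximizing a
hypercontractive ratio among functions supported on $\f$. By maximality, this
measure inherits the hypercontractive inequality of the product measure, with the
same exponents. Passing to an extremal object in this way is an old device, used for
instance to find expanding subgraphs \cite{KS} and, with entropy, in \cite{GGMT}.

Several recent papers treat related questions. Coalitions over large alphabets are
studied in \cite{CG,Fr26}, and the structure of functions with bounded total
influence under biased measures in \cite{KLLM,LM,FM}. We do not use these results,
and as far as we know they do not give the bounds above.

\subsubsection*{Entropy}

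For probability measures on a finite set, $D(Q\|P)=\E_Q\ln(Q/P)$, and $d(t\|t_0)$ is
this quantity for Bernoulli measures with means $t$ and $t_0$. We use the chain rule,
convexity, the data processing inequality and the following standard facts (see
e.g.\ \cite{CT}). If $Q$ is supported on $A$, then $D(Q\|P)\ge\ln(1/P(A))$, with
equality when $Q=P(\cdot\,|A)$. For any function $\phi$,
\begin{equation}\label{DV}
\E_Q\phi-D(Q\|P)\le\ln\E_Pe^{\phi}.
\end{equation}
Finally, if $P$ is a product measure on a discrete cube, then superadditivity and
Pinsker's inequality give
\begin{equation}\label{Pin}
2\sum_i\bigl(Q(x_i=1)-P(x_i=1)\bigr)^2\le D(Q\|P).
\end{equation}

\subsubsection*{A problem}

Our results are sharp in the exponent, but we have not determined the lower order
factors. In particular we do not know the answer to the following.

\begin{question}
Does Theorem~\ref{main}(a) hold with $b=\kappa$? Is the threshold in
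Theorem~\ref{half} equal to $\exp[-\Theta(n(\log\log n/\log n)^2)]$?
\end{question}

\section{Coalitions}\label{s:pos}

Fix $0<r_1<s_1<1$. Let $P$ be the law of a pair $Y\sub X$ of random subsets of $V$
for which the pairs $(X_i,Y_i)$ are independent and equal to $(1,1)$, $(1,0)$, $(0,0)$
with probabilities $r_1$, $s_1-r_1$, $1-s_1$. The marginals are $P_X=\mu_{s_1}$ and
$P_Y=\mu_{r_1}$. For any other law $Q$ on such pairs, we abbreviate $D(Q\|P)$,
$D(Q_X\|P_X)$ and $D(Q_Y\|P_Y)$ to $D(Q)$, $D(Q_X)$ and $D(Q_Y)$. For $p>1$ let
$p'=p/(p-1)$, and set
\begin{equation}\label{qstar}
a=\frac{\ln r_1}{\ln s_1},\qquad
M=\max\Bigl\{\frac1{s_1},\frac1{1-r_1}\Bigr\},\qquad
q^*=a(p-1)M^{-1/(p-1)}.
\end{equation}
Note that $q^*/p\to a$ as $p\to\infty$.

Our first lemma is a hypercontractive inequality for $P$, in the entropy form of
\cite{AG,Nair}. It is known in general that the limiting ratio of the exponents is
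given by the best constant in an inequality like \eqref{sdpi} below
\cite{AG,AGKN}. We give a direct proof, since we need explicit exponents.

\begin{lemma}\label{HC}
If $q^*\ge1$, then for every $Q$,
\[
\frac1p\,D(Q_X)+\Bigl(1-\frac1{q^*}\Bigr)D(Q_Y)\le D(Q).
\]
\end{lemma}

\begin{proof}
Suppose first that $|V|=1$. Let $R$ be the law of $X$ when $Y$ is drawn from $Q_Y$
and $X$ is then drawn from $P(\cdot\,|Y)$. We claim that
\begin{equation}\label{sdpi}
a\,D(R\|P_X)\le D(Q_Y).
\end{equation}
Write $Q_Y(0)=z(1-r_1)$, so that $0\le z\le1/(1-r_1)$ and $R(0)=z(1-s_1)$. With
$\psi_t(z)=d(z(1-t)\|1-t)$, the claim is that $\Delta:=\psi_{r_1}-a\psi_{s_1}$ is
nonnegative. We have $\Delta(1)=\Delta'(1)=0$, and $\Delta(0)=0$ by the definition of
$a$. Also
\[
\frac{\psi_{r_1}''(z)}{\psi_{s_1}''(z)}
=\frac{1-r_1}{1-s_1}\cdot\frac{1-z(1-s_1)}{1-z(1-r_1)}
\]
is strictly increasing. So there is a $z_0$ such that $\Delta$ is strictly concave to
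the left of $z_0$ and convex to the right. If $z_0\ge1$ we would have $\Delta(0)<0$,
so $z_0<1$. Then $\Delta\ge0$ to the right of $z_0$ by convexity, and hence on
$[0,z_0]$ by concavity. This proves \eqref{sdpi}.

Now let $\phi=R/P_X$, so that $0\le\phi\le M$, and write $\lambda=p'$. By \eqref{DV},
\begin{align*}
\frac1pD(Q_X)-D(Q_X\|R)
&=\frac1\lambda\Bigl[\E_{Q_X}\ln\phi^{\lambda-1}-D(Q_X\|R)\Bigr]\\
&\le\frac1\lambda\ln\E_{P_X}\phi^\lambda
\ \le\ \frac1\lambda\,\E_{P_X}\bigl[\phi^\lambda-1-\lambda(\phi-1)\bigr].
\end{align*}
For $t\in[0,M]$ we have
\[
t^\lambda-1-\lambda(t-1)\le\lambda(\lambda-1)M^{\lambda-1}(t\ln t-t+1),
\]
since both sides vanish at $t=1$ together with their first derivatives, and the
second derivatives satisfy the same inequality. With \eqref{sdpi} this gives
\[
\frac1pD(Q_X)-D(Q_X\|R)\le(\lambda-1)M^{\lambda-1}D(R\|P_X)\le\frac1{q^*}D(Q_Y).
\]
By data processing, $D(Q_X\|R)\le D(Q)-D(Q_Y)$, and the case $|V|=1$ follows.

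In general, order $V$, apply this case to the law of $(X_i,Y_i)$ given
$(X_j,Y_j)_{j<i}$, take expectations and sum over $i$. By the chain rule the right
sides sum to $D(Q)$. By convexity, the expected divergence of $X_i$ does not increase
if we condition on $(X_j)_{j<i}$ only, and these smaller terms sum to $D(Q_X)$.
The same applies to $Y$.
\end{proof}

The second lemma says that a down-set is large if it carries a measure that seldom
pushes a coordinate toward 0. The proof is a sequential coupling in the style of
Marton \cite{Marton}.

\begin{lemma}\label{couple}
Let $Y$ be a random member of a down-set $\f\sub2^V$, and let
$\pi_i=\Pr(Y_i=1\mid (Y_j)_{j\ne i})$. Then for any $r\in(0,1)$ and $T\sub V$,
\[
h_r(\f_{|T})\le\frac1{1-r}\sum_{i\in T}\E(r-\pi_i)_+ .
\]
\end{lemma}

\begin{proof}
Order $V$ and let $\bar\pi_i=\Pr(Y_i=1\mid(Y_j)_{j<i})$. This is a conditional
expectation of $\pi_i$, so $\E(r-\bar\pi_i)_+\le\E(r-\pi_i)_+$. Let the $\omega_i$ be
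uniform on $[0,1]$, independent of each other and of $Y$, and set
\[
Y'=\{i\in Y\cap T:\ \bar\pi_i\omega_i\le r\}.
\]
Then $Y'\in\f_{|T}$. Given $(Y_j,\omega_j)_{j<i}$, an element $i$ of $T$ belongs to
$Y'$ with probability $\min\{\bar\pi_i,r\}$. By the chain rule and convexity, the law
$\nu$ of $Y'$ therefore satisfies
\[
h_r(\f_{|T})\le D(\nu\|\mu_r)\le\sum_{i\in T}\E\, d(\min\{\bar\pi_i,r\}\|r).
\]
Finally, $d(t\|r)\le(r-t)/(1-r)$ for $t\in[0,r]$, because $d(\cdot\|r)$ is convex,
vanishes at $r$, and is at most $r/(1-r)$ at 0.
\end{proof}

We come to the main step. The constants are tracked only for the sake of
Theorem~\ref{half}; for Theorem~\ref{core} all that matters is that they do not depend
on $V$, $\f$, $L$ or $\eta$.

\begin{prop}\label{prop}
Let $0<r<r_1<s_1<s<1$ and $1<p\le q<q^*$, with $q^*$ as in \eqref{qstar}. Set
\[
\rho=\frac{1-s_1}{1-r_1},\qquad \beta=1-\frac{r_1}{s_1},\qquad
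\gamma=\frac{s-s_1}{1-s_1}.
\]
Let $\zeta\in(0,1]$ satisfy $2\zeta\rho q\le r_1-r$, and set $\xi=\zeta/(4p')$ and
\[
K=\frac1{\xi^2}\left[\frac2{\gamma^2}
+\frac{(1-s_1)q}{s_1\beta^2(1-q/q^*)}\Bigl(\frac2\beta\Bigr)^{p'}\right].
\]
Then for any down-set $\f\sub2^V$ with $h_s(\f)\le L$ and any $\eta>0$, there is an
$S\sub V$ with
\[
|S|\le\frac{KL}{\eta}\qquad\mbox{and}\qquad
h_r(\f_{|V\sm S})\le\frac{KL}{1-r}\,(\zeta\rho)^{-q}\,\eta^{q/p-1}.
\]
\end{prop}

\begin{proof}
We first smooth $\f$. Given $x\sub V$, form $Z_x$ by adding each $i\notin x$ to $x$
independently with probability $\gamma$, and let $w(x)=\Pr(Z_x\in\f)$. Then
$0\le w\le1$, $w$ vanishes outside $\f$, and $\E_Pw(X)=\mu_s(\f)\ge e^{-L}$.

Choose nonnegative functions $u,v$ on $2^V$ to maximize
\[
\Lambda=\E_P[w(X)u(X)v(Y)]
\]
subject to $\|u\|_{L^p(P_X)}=\|v\|_{L^{q'}(P_Y)}=1$, where $q'=q/(q-1)$. Since
$u=v=1$ is allowed, $\Lambda\ge e^{-L}$. Our measure is
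\[
Q(x,y)=\Lambda^{-1}w(x)u(x)v(y)P(x,y).
\]
Under $Q$ we have $Y\sub X\in\f$, so $Y\in\f$. Write
\[
U=wu,\qquad G(x)=\E_P[v(Y)\mid X=x],\qquad H(y)=\E_P[U(X)\mid Y=y].
\]
Each of $u,v$ is optimal given the other, so the equality case of H\"older's
inequality gives $u=(wG/\Lambda)^{p'-1}$ and $v=(H/\Lambda)^{q-1}$. Hence
\begin{equation}\label{marg}
Q_X=u^pP_X=(wG/\Lambda)^{p'}P_X,\qquad Q_Y=v^{q'}P_Y=(H/\Lambda)^qP_Y.
\end{equation}

\mn
{\em Claim A.} For all $A,B\sub2^V$,
\begin{equation}\label{rel}
Q(X\in A,\,Y\in B)\le Q_X(A)^{1/p}\,Q_Y(B)^{1-1/q}.
\end{equation}
Moreover,
\begin{equation}\label{ent}
\E_Q\ln\frac1{w(X)}\le L\qquad\mbox{and}\qquad
D(Q)-D(Q_X)\le\frac{2qL}{1-q/q^*}.
\end{equation}

\mn
{\em Proof.} By the maximality of $\Lambda$,
\[
\E_P[w(X)\,(u\one_A)(X)\,(v\one_B)(Y)]\le\Lambda\|u\one_A\|_p\|v\one_B\|_{q'},
\]
and by \eqref{marg} this is \eqref{rel}. Also by \eqref{marg},
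$\E_Q\ln u(X)=D(Q_X)/p$ and $\E_Q\ln v(Y)=D(Q_Y)/q'$. So the definition of $Q$ gives
\begin{equation}\label{ident}
\Bigl[D(Q)-\frac1pD(Q_X)-\Bigl(1-\frac1q\Bigr)D(Q_Y)\Bigr]+\E_Q\ln\frac1{w(X)}
=\ln\frac1\Lambda\le L.
\end{equation}
By Lemma~\ref{HC} the bracket is at least $(1/q-1/q^*)D(Q_Y)$, so both terms on the
left are nonnegative. This gives the first part of \eqref{ent}, and also
$D(Q_Y)\le qL/(1-q/q^*)$. The second part follows, since \eqref{ident} implies
$D(Q)-D(Q_X)\le L+D(Q_Y)$. \hfill$\Box$

\medskip
Next consider the event that adding $i$ to $X$ would noticeably decrease its weight:
\[
A_i=\{x:\ i\notin x,\ U(x)>(1+\zeta)U(x+i)\}.
\]

\mn
{\em Claim B.} $\sum_iQ_X(A_i)\le KL$.

\mn
{\em Proof.} Let $x\in A_i$. The function $U$ is a constant multiple of
$w^{p'}G^{p'-1}$, so $w(x)$ and $G(x)$ are positive. Since
$(1+\xi)^{2p'}\le e^{\zeta/2}\le1+\zeta$, one of the following holds:
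\begin{itemize}
\item[(i)] $w(x)>(1+\xi)w(x+i)$;
\item[(ii)] $w(x)\le(1+\xi)w(x+i)$ and $G(x)>(1+\xi)G(x+i)$.
\end{itemize}
We bound the total $Q_X$-weight of the pairs $(x,i)$ of each type.

For (i), fix $x$ and condition $Z_x$ on lying in $\f$. The conditional law has
divergence $\ln(1/w(x))$ from the original one, which is a product measure. If $(x,i)$
is of type (i), the conditional probability that $i\in Z_x$ is
\[
\frac{\gamma\,w(x+i)}{w(x)}<\frac{\gamma}{1+\xi}\le\gamma-\frac{\gamma\xi}2 .
\]
By \eqref{Pin} there are at most $2(\gamma\xi)^{-2}\ln(1/w(x))$ such $i$. So by
\eqref{ent}, pairs of type (i) contribute at most $2L/(\gamma\xi)^2$.

For (ii), write $x'=x+i$. Under $P(\cdot\,|X=x')$ we have $Y_i=0$ with probability
$\beta$, and given this, $Y$ has law $P(\cdot\,|X=x)$. Hence $G(x')\ge\beta G(x)$, and
\eqref{marg} gives
\begin{equation}\label{up}
Q_X(x)\le\frac{1-s_1}{s_1}\Bigl(\frac2\beta\Bigr)^{p'}Q_X(x').
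\end{equation}
In particular $Q_X(x')>0$, and
\[
Q(Y_i=0\mid X=x')=\frac{\beta G(x)}{G(x')}>\beta+\beta\xi .
\]
By \eqref{Pin}, the number of pairs of type (ii) that lead to a given $x'$ is at most
$D(Q_{Y|X=x'}\|P_{Y|X=x'})/(2\beta^2\xi^2)$. The average of this divergence over
$x'\sim Q_X$ is $D(Q)-D(Q_X)$. So by \eqref{up} and \eqref{ent}, pairs of type (ii)
contribute at most
\[
\frac{1-s_1}{s_1}\Bigl(\frac2\beta\Bigr)^{p'}\frac{qL}{\beta^2\xi^2(1-q/q^*)} .
\]
The two contributions add up to $KL$. \hfill$\Box$

\medskip
We now show that the corresponding events for $Y$ are much rarer. Let
$\pi_i=Q(Y_i=1\mid(Y_j)_{j\ne i})$.

\mn
{\em Claim C.} $\E_Q(r-\pi_i)_+\le(\zeta\rho)^{-q}\,Q_X(A_i)^{q/p}$ for each $i$.

\mn
{\em Proof.} Let
\[
B_i=\{y:\ i\notin y,\ Q_Y(y)>0,\ Q(X\in A_i\mid Y=y)>\zeta\rho\}.
\]
By \eqref{rel}, $\zeta\rho\,Q_Y(B_i)\le Q_X(A_i)^{1/p}Q_Y(B_i)^{1-1/q}$, so
$Q_Y(B_i)\le(\zeta\rho)^{-q}Q_X(A_i)^{q/p}$. It remains to show that
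\begin{equation}\label{piB}
\E_Q(r-\pi_i)_+\le Q_Y(B_i).
\end{equation}

Fix $y$ with $i\notin y$ and $Q_Y(\{y,y+i\})>0$, and consider the value of $\pi_i$ on
$\{y,y+i\}$. If $Q_Y(y)=0$ then $\pi_i=1$. If $y\in B_i$ we use
$(r-\pi_i)_+\le1-\pi_i$, which shows that $\{y,y+i\}$ contributes at most $Q_Y(y)$ to
the left side of \eqref{piB}. So it is enough to prove that $\pi_i\ge r$ when
$Q_Y(y)>0$ and $y\notin B_i$.

Draw $X$ from $P(\cdot\,|Y=y)$, and let $X^0$ and $X^1$ be $X$ with its $i$th
coordinate set to 0 and to 1. We have $X_i=0$ with probability $\rho$, independently
of the other coordinates. Thus
\[
H(y+i)=\E U(X^1),\qquad H(y)=(1-\rho)\E U(X^1)+\rho\,\E U(X^0),
\]
and
\[
\rho\,\E[U(X^0)\one_{A_i}(X^0)]=H(y)\,Q(X\in A_i\mid Y=y)\le\zeta\rho H(y).
\]
If $X^0\notin A_i$ then $U(X^0)\le(1+\zeta)U(X^1)$. Therefore
\[
H(y)\le(1+\zeta\rho)H(y+i)+\zeta\rho H(y),
\]
and so $H(y+i)\ge(1-2\zeta\rho)H(y)$. It follows that $(H(y+i)/H(y))^q\ge\sigma$, where
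$\sigma:=1-2\zeta\rho q\ge1-(r_1-r)$. By \eqref{marg},
\[
\pi_i\ge\frac{r_1\sigma}{r_1\sigma+1-r_1}\ge r_1\sigma\ge r,
\]
as required. \hfill$\Box$

\medskip
To finish, let $S=\{i:Q_X(A_i)>\eta\}$. Claim B gives $|S|\le KL/\eta$, and Claims B
and C give
\[
\sum_{i\notin S}\E_Q(r-\pi_i)_+\le(\zeta\rho)^{-q}\eta^{q/p-1}KL .
\]
Now apply Lemma~\ref{couple} with $Y\sim Q_Y$ and $T=V\sm S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Choose $r<r_1<s_1<s$ with $a>b$. Then choose $p$ so large that $q^*>bp$, set $q=bp$,
and fix an admissible $\zeta$. These choices depend only on $r$, $s$ and $b$. We may
assume $L:=h_s(\f)>0$, and then Proposition~\ref{prop} with $\eta=KL/m$ gives the
theorem.
\end{proof}

The next lemma converts a large random coalition into a change of bias.

\begin{lemma}\label{rand}
Let $\f\sub2^{[n]}$ be a down-set with $h_{1/2}(\f)\le L$. Let $\theta\in(1/2,1)$ and
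$\tau>0$, and suppose $L+1\le2\tau^2n$. Then there is a $T\sub[n]$ with
$|T|\ge(\theta-\tau)n$ and $h_{1/(2\theta)}(\f_{|T})\le2L$.
\end{lemma}

\begin{proof}
Let $t=e^{-L}$ and $s=1/(2\theta)$, and draw $T$ from $\mu_\theta$. A $\mu_s$-random
subset of $T$ is a uniform subset of $[n]$, so $\E\mu_s(\f_{|T})=\mu(\f)\ge t$. By
Hoeffding's inequality, $\eps:=\Pr(|T|<(\theta-\tau)n)\le e^{-2\tau^2n}\le t/2$. Hence
some $T$ with $|T|\ge(\theta-\tau)n$ has $\mu_s(\f_{|T})\ge(t-\eps)/(1-\eps)$. This is
at least $t^2$, since $t-\eps-t^2(1-\eps)=(1-t)(t-\eps(1+t))\ge0$.
\end{proof}

In the next two proofs we assume, as we may, that $\f=f^{-1}(1)$ is a down-set.

\begin{proof}[Proof of Theorem \ref{main}{\rm (a)}]
Fix $\tau>0$ so small that $\theta:=1/2+\delta+2\tau$ satisfies $\theta<1$ and
$b<1/\log(2\theta)$, and assume $n\ge\tau^{-2}$. If $L>\tau^2n$ then
$L\le\tau^{-2(b-1)}n(L/n)^b$, and $S=\emptyset$ will do.

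Otherwise take $T$ from Lemma~\ref{rand}. Apply Theorem~\ref{core} to $\f_{|T}$ with
$r=1/2$, $s=1/(2\theta)$ and $m=\tau n$, noting that $\ln r/\ln s=1/\log(2\theta)$.
This gives a $T'\sub T$ with $|T'|\ge(1/2+\delta)n$ and
\[
h_{1/2}(\f_{|T'})\le C\tau n\Bigl(\frac{2L}{\tau n}\Bigr)^b .
\]
By \eqref{Jh}, $S=[n]\sm T'$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{half}{\rm (a)}]
Let $L=n/(\log n)^{2+\eps}$ and $\tau=c/\ln n$, where $c=c(\eps)>0$ is a small
constant. Lemma~\ref{rand} with $\theta=1/2+2\tau$ gives a $T$ with
$|T|\ge(1/2+\tau)n$ and $h_s(\f_{|T})\le2L$, where $s=1/(1+4\tau)$. We apply
Proposition~\ref{prop} to $\f_{|T}$ with
\[
r=\tfrac12,\quad r_1=\tfrac34,\quad s_1=1-8\tau,\quad
p=1+\tfrac\eps2,\quad q=2\ln n,\quad \zeta=1 .
\]
For large $n$ we have $M=4$, $a\ge1/(32\tau)$, $\rho=32\tau$, $\beta\ge1/5$ and
$\gamma\ge1/2$. So if $c$ is small enough, then $q^*\ge2q$ and
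$2\zeta\rho q=128c\le1/4$, and the hypotheses hold. Since $(1-s_1)q=16c$, the constant
$K$ is bounded in terms of $\eps$.

Take $\eta=(\rho/e)^p$. The number of coordinates deleted from $T$ is at most
\[
2KL/\eta=O\bigl(n(\log n)^{-1-\eps/2}\bigr)\le\tau n .
\]
The remaining set $T'$ therefore has size at least $n/2$, and
\[
h_{1/2}(\f_{|T'})\le\frac{4KL}{\eta}\,e^{-q}\le2\tau n\cdot n^{-2}\le\frac1n .
\]
The result follows from \eqref{Jh}.
\end{proof}

\section{Examples}\label{s:ex}

Given $k$-subsets $E_1,\ldots,E_m$ of $[n]$, not necessarily distinct, let $\f$ be the
down-set of all sets containing none of them. Our examples are the indicators of such
families; exchanging 0 and 1 in the input makes them increasing. By Harris' inequality
(decreasing events are positively correlated), for $t\le1/2$,
\begin{equation}\label{harris}
h_t(\f)\le-m\ln(1-t^k)\le2mt^k .
\end{equation}
In the other direction we use Janson's inequality \cite[Theorem 2.18]{JLR}. It says
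that if $F_1,\ldots,F_N$ are nonempty subsets of $T$, then a uniform random subset of
$T$ contains none of them with probability at most $\exp[-\lambda^2/\bar\Delta]$,
where $\lambda=\sum_j2^{-|F_j|}$ and $\bar\Delta$ is the sum of $2^{-|F_j\cup F_l|}$
over ordered pairs $(j,l)$, including $j=l$, with $F_j\cap F_l\ne\emptyset$.

\begin{lemma}\label{ex}
Fix $\theta\in[1/2,1)$ and $c_0>0$. There is a $C$ such that the following holds for
large $n$. If $1\le k\le c_0\log n$ and $m=\lceil20n\theta^{-k}\rceil$, then
$E_1,\ldots,E_m$ can be chosen so that
\[
h_{1/2}(\f_{|T})\ge\frac{n2^{-k}}{C\log^2n}\qquad\mbox{whenever }|T|\ge\theta n .
\]
\end{lemma}

\begin{proof}
Choose the $E_j$ independently and uniformly. If $|T|\ge\theta n$, then
\[
\Pr(E_j\sub T)\ge(\theta-k/n)^k\ge\theta^k/2 .
\]
So the number $N_T$ of $j$ with $E_j\sub T$ is binomial with mean at least $10n$, and
Chernoff's inequality \cite[Theorem 2.1]{JLR} gives $\Pr(N_T<5n)\le e^{-5n/4}$. With
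probability $1-o(1)$, therefore, $N_T\ge5n$ for all such $T$.

Next let $W_j$ be the sum of $2^{-|E_l\sm E_j|}$ over $l\ne j$ with
$E_l\cap E_j\ne\emptyset$. Given $E_j$, this is a sum of independent random variables
with values in $[0,1]$. For $l\ne j$,
\[
\E\,2^{|E_l\cap E_j|}=\sum_{A\sub E_j}\Pr(A\sub E_l)\le(1+k/n)^k\le1+2k^2/n .
\]
Since $2^i\le2(2^i-1)$ for $i\ge1$, and $m2^{-k}\le21n$, we get
$\E W_j\le m2^{-k}\cdot4k^2/n\le84k^2$. Hence
$\E e^{W_j}\le e^{2\E W_j}\le e^{168k^2}$. By Markov's inequality and a union bound,
with probability at least $1-1/n$,
\[
\max_jW_j\le168k^2+\ln(nm)=O(\log^2n).
\]

Fix $E_j$'s with both properties, and apply Janson's inequality to those contained in
$T$. We have $\lambda=N_T2^{-k}\ge5n2^{-k}$ and
$\bar\Delta\le\lambda(1+\max_jW_j)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm (b)}]
Use Lemma~\ref{ex} with $\theta=1/2+\delta$ and $k=\lceil\kappa\log(42n/L)\rceil$,
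which is $O(\log n)$. By \eqref{harris},
\[
h_{1/2}(\f)\le42n(1+2\delta)^{-k}\le L .
\]
On the other hand $2^{-k}\ge\frac12(L/(42n))^\kappa$, so the lemma and \eqref{Jh} give
the stated bound on $J_S^+(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{half}{\rm (b)}]
Use Lemma~\ref{ex} with $\theta=1/2$ and $k=\lfloor\frac12\log n\rfloor$. For large $n$
it gives $h_{1/2}(\f_{|T})\ge n^{1/3}$ whenever $|T|\ge n/2$.

To bound $\mu(\f)$ we lower the bias slightly. Let $y=(\ln\ln n)/k$ and $t=1/2-y$. By
\eqref{harris},
\[
h_t(\f)\le42n(1-2y)^k\le42n/(\ln n)^2 .
\]
The density of $\mu_t$ with respect to $\mu$ has second moment $(1+4y^2)^n$, so the
Cauchy--Schwarz inequality gives $\mu_t(\f)^2\le\mu(\f)(1+4y^2)^n$. Thus
\[
h_{1/2}(\f)\le2h_t(\f)+4y^2n=O\bigl(n(\log\log n/\log n)^2\bigr).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} R. Ahlswede and P. G\'acs, Spreading of sets in product spaces and
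hypercontraction of the Markov operator, {\em Ann. Probab.} {\bf 4} (1976), 925--939.

\bibitem{AL} M. Ajtai and N. Linial, The influence of large coalitions,
{\em Combinatorica} {\bf 13} (1993), 129--145.

\bibitem{Alon} N. Alon, On the density of sets of vectors, {\em Discrete Math.}
{\bf 46} (1983), 199--202.

\bibitem{AMS} N. Alon, G. Moshkovitz and N. Solomon, Traces of hypergraphs,
{\em J. London Math. Soc.} {\bf 100} (2019), 498--517.

\bibitem{AGKN} V. Anantharam, A. Gohari, S. Kamath and C. Nair, On maximal
correlation, hypercontractivity, and the data processing inequality studied by Erkip
and Cover, arXiv:1304.6133.

\bibitem{BL} M. Ben-Or and N. Linial, Collective coin flipping, in
{\em Randomness and Computation} (S. Micali, ed.), JAI Press, 1989, 91--115.

\bibitem{BKK} J. Bourgain, J. Kahn and G. Kalai, Influential coalitions for Boolean
functions, arXiv:1409.3033.

\bibitem{BKK1} J. Bourgain, J. Kahn and G. Kalai, Influential coalitions for Boolean
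functions I: Constructions, {\em Theory of Computing} {\bf 20}(4) (2024), 1--13.

\bibitem{CG} E. Chattopadhyay and M. Gurumukhani, A resolution of Friedgut's
conjecture on influential coalitions, arXiv:2609.16401.

\bibitem{CT} T. M. Cover and J. A. Thomas, {\em Elements of Information Theory},
2nd ed., Wiley, 2006.

\bibitem{FM} Y. Filmus and D. Minzer, On the proof of Friedgut's DNF conjecture,
arXiv:2611.40054.

\bibitem{Frankl} P. Frankl, On the trace of finite sets, {\em J. Combin. Theory
Ser. A} {\bf 34} (1983), 41--45.

\bibitem{Fr98} E. Friedgut, Boolean functions with low average sensitivity depend on
few coordinates, {\em Combinatorica} {\bf 18} (1998), 27--35.

\bibitem{Fr26} E. Friedgut, Small influential coalitions in $[0,1]^n$ via the junta
theorem, arXiv:2610.03086.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of
Marton, {\em Ann. of Math.} {\bf 201} (2025), 515--549.

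\bibitem{JLR} S. Janson, T. \L uczak and A. Ruci\'nski, {\em Random Graphs},
Wiley, 2000.

\bibitem{KK} J. Kahn and G. Kalai, Functions without influential coalitions,
arXiv:1308.2794.

\bibitem{KKL} J. Kahn, G. Kalai and N. Linial, The influence of variables on Boolean
functions, {\em Proc. 29th FOCS} (1988), 68--80.

\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer, Hypercontractivity for
global functions and sharp thresholds, {\em J. Amer. Math. Soc.} {\bf 37} (2024),
245--279.

\bibitem{KS} J. Koml\'os and E. Szemer\'edi, Topological cliques in graphs II,
{\em Combin. Probab. Comput.} {\bf 5} (1996), 79--90.

\bibitem{LM} C. Liu and B. Meng, Bounded relative boundary implies narrow DNF
approximation, arXiv:2609.00240.

\bibitem{Marton} K. Marton, A simple proof of the blowing-up lemma,
{\em IEEE Trans. Inform. Theory} {\bf 32} (1986), 445--446.

\bibitem{Nair} C. Nair, Equivalent formulations of hypercontractivity using
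information measures, {\em Proc. International Zurich Seminar on Communications},
2014.

\end{thebibliography}

\end{document}
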